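# Which varieties are orbit varieties? An answer to Fulton's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fulton asked whether every variety with quotient singularities is the quotient of a smooth variety by a finite group. Over ℂ, we show that the answer is yes in dimension at most 2 and no in every dimension at least 3. One counterexample is a rational projective threefold with a curve of $E_8$ singularities. Another is a complete toric threefold with a single singular point. In contrast, the answer is yes for quasi-projective threefolds with isolated singularities, and for every quasi-projective variety after removing a closed subset of codimension at least 3. This codimension is optimal.

## 1. Introduction

Varieties are complex, irreducible and separated. A variety has *quotient singularities* if it is analytically locally the quotient of a smooth variety by a finite group. It is a *global quotient* if it is isomorphic to $U/G$, with $U$ a smooth variety and $G$ a finite group. The map $U\to U/G$ is then finite, and we may assume that $G$ acts faithfully. Allowing $U$ to be disconnected gives nothing more, since one can pass to a component and its stabilizer.

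Losik, Michor and Popov [LMP] showed how to recover invariant tensor fields on $U$ from the orbit variety $U/G$ and its reflection divisor, which records the branching of $U\to U/G$. For linear actions they also lifted automorphisms. The underlying existence problem is to decide which varieties occur as such orbit varieties. Quotient singularities are clearly necessary.

**Question** (Fulton; see [GS, Question 1.1]). *Is every variety with quotient singularities a global quotient?*

The group and the branch divisor are both unrestricted. So the usual obstructions to uniformizing a given orbifold do not answer the question.

### Previous results

Let $X$ have quotient singularities.

- $X$ is the quotient of a smooth scheme by a linear algebraic group (Edidin–Hassett–Kresch–Vistoli [EHKV]).
- If $X$ is quasi-projective, it has a smooth finite cover, not necessarily Galois (Kresch–Vistoli [KV]). It is also Zariski locally a global quotient (Kresch [Kr]).
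- The answer is yes if $X$ is a quasi-projective quotient of a smooth variety by a torus acting with finite stabilizers. This includes quasi-projective simplicial toric varieties (Geraschenko–Satriano [GS]). Monahan [Mo] deduced the same for quasi-projective horospherical varieties.
- One cannot require $G$ to be abelian when the singularities are abelian, or the cover to be toric when $X$ is toric [GS].

To my knowledge, no counterexample to the question itself was known, and the case of arbitrary surfaces had not been settled.

### New results

**Theorem A.** *There is a rational projective threefold $X$ that is not a global quotient, whose singular locus is a smooth curve along which $X$ is locally isomorphic to the quotient singularity*
$$\{x^2+y^3+z^5=0\}\times\mathbb C .$$
*For every $n\ge3$, the variety $X\times\mathbb P^{n-3}$ is not a global quotient, even after removing any closed subset of codimension at least 4. There is also a projective threefold with the same local singularities and ample canonical class that is not a global quotient.*

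**Theorem B.** *There is a complete toric threefold with exactly one singular point, of type $\mathbb C^3/\{\pm1\}$, that is not a global quotient.*

**Theorem C.** *Let $X$ be a variety with quotient singularities.*

1. *If $\dim X\le2$, then $X$ is a global quotient.*
2. *If $X$ is a quasi-projective threefold with isolated singularities, then $X$ is a global quotient.*
3. *If $X$ is quasi-projective, then $X\setminus B$ is a global quotient for some closed subset $B$ of codimension at least 3.*

Thus Fulton's question has a positive answer in dimension $n$ exactly when $n\le2$. Neither "quasi-projective" nor "isolated" can be dropped from (2), and the codimension in (3) is optimal. Theorem B also shows that quasi-projectivity cannot be dropped from the toric theorem of [GS].

### Standard facts

A *reflection* is a nontrivial linear map of finite order that fixes a hyperplane pointwise. We use the following results.

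- **Cartan; Chevalley–Shephard–Todd.** A finite group action on a complex manifold is linearizable near a fixed point. A linear quotient $T/R$, with $R\subset GL(T)$ finite, is smooth if and only if $R$ is generated by reflections. For the basic theory and classification of reflection groups, see [LT].
- **Purity.** A finite surjection from a normal variety to a smooth variety is étale if it is étale in codimension one.
- **Connectedness** [La, Theorem 3.3.3]. Let $f:Z\to\mathbb P^r$ be a morphism from an irreducible variety, and let $L$ be a linear subspace of codimension less than $\dim\overline{f(Z)}$. If $f$ is proper over an open set containing $L$, then $f^{-1}(L)$ is connected.

## 2. A lifting theorem

Let $V=\mathbb C^2$ and let $H\subset SL(V)$ be the binary icosahedral group. It is perfect, and its only proper normal subgroups are $1$ and $\{\pm1\}$. It acts freely on $V\setminus0$. Its ring of invariants is generated in degrees 12, 20 and 30, and $V/H\cong\{x^2+y^3+z^5=0\}$.

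**Lemma 2.1.** *Let $T$ be a three-dimensional vector space, $\Gamma\subset GL(T)$ a finite group, and*
$$1\to R\to\Gamma\to H\to1$$
*an exact sequence. Suppose that $T/R$ is smooth and that $H$ acts on its tangent space at the origin as $V\oplus\mathbb C$. Then $I=[\Gamma,\Gamma]$ maps isomorphically onto $H$, and $T^I$ is the set-theoretic preimage of $(T/R)^H$.*

*Proof.* Since $R$ is a reflection group, we can write
$$T=T^R\oplus T_1\oplus\dots\oplus T_r,\qquad R=R_1\times\dots\times R_r,$$
with $R_i$ an irreducible reflection group on $T_i$. The group $\Gamma$ permutes the $T_i$ through a homomorphism $H\to S_r$. This homomorphism is trivial, because $H$ is perfect and $r\le3$. Hence
$$T/R=T^R\times\prod_i T_i/R_i$$
equivariantly, and $V$ occurs in the tangent space of one factor. We claim that this factor is $T^R$.

Suppose instead that it is $T_i/R_i$. Then $R_i$ has rank 2 or 3. Choose homogeneous basic invariants spanning an $H$-stable space. Two of them, $f_1$ and $f_2$, have the same degree $a$ and span $V^*$. In rank 3 there is one more, $f_3$, and it is $H$-invariant.

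By the Shephard–Todd classification, an irreducible reflection group of rank 3 is either $G(m,p,3)$, with degrees $m,2m,3m/p$, or has one of the degree sequences
$$(2,6,10),\quad(4,6,14),\quad(6,9,12),\quad(6,12,18),\quad(6,12,30).$$
A repeated degree forces $p=3$. So the degrees $d_j$ of $R_i$ are $(a,a)$ or $(a,a,2a)$. In either case, the number $\sum(d_j-1)$ of reflections in $R_i$ is less than $4a$.

For each reflecting hyperplane $A\subset T_i$, let $\alpha_A$ be a linear equation and let $e_A\ge2$ be the order of its pointwise stabilizer in $R_i$. The discriminant $\delta=\prod\alpha_A^{e_A}$ is $R_i$-invariant, and
$$\deg\delta=\sum e_A\le2\sum(e_A-1)<8a.$$
The group $H$ acts on $\delta$ by a character, so it fixes $\delta$.

Write $\delta$ as a polynomial in the basic invariants. The coefficient of each power of $f_3$ is an $H$-invariant form in $f_1,f_2$ of degree less than 8, hence a constant. Thus $\delta$ is constant or a scalar multiple of a power of $f_3$. It follows that $\{\delta\ne0\}\subset T_i/R_i$ has cyclic fundamental group. But $R_i$ acts freely on the connected complement of its reflecting hyperplanes, so $R_i$ is cyclic. This contradicts its irreducibility in dimension at least 2, and proves the claim.

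Therefore $T=V\oplus T'$, where $\Gamma$ acts on $V$ through $H$ and $T'$ is a $\Gamma$-stable line. This embeds $\Gamma$ in $H\times\mathbb C^*$, with surjective first projection. As $H$ is perfect, $[\Gamma,\Gamma]=H\times1$. Finally, $T/R=V\times(T'/R)$, and the preimage of its $H$-fixed locus is $T'=T^I$. ∎

Let $H$ act trivially on a second copy of $\mathbb C^2$, and put
$$P^\circ=\mathbb P(V\oplus\mathbb C^2)\setminus\mathbb P(V),\qquad S=\mathbb P(\mathbb C^2)\subset P^\circ .$$
The group $H$ fixes the line $S$ pointwise and acts freely on $P^\circ\setminus S$.

**Theorem 2.2.** *Let $M$ be a smooth threefold with an action of $H$ and a finite surjective equivariant morphism $\varphi:M\to P^\circ$. Suppose that $H$ fixes every point of $\varphi^{-1}(S)$, with tangent representation $V\oplus\mathbb C$. (For example, $M=P^\circ$.)*

*Let $X$ be a normal variety containing $M/H$ as a dense open subset. Let $Y$ be the normalization of $X$ in the function field of $M/\{\pm1\}$. If $X=U/G$ with $U$ smooth and $G$ finite, then $Y=U/G_0$ for a normal subgroup $G_0\subset G$. In particular, $Y$ has quotient singularities.*

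The proof uses connectedness to show that an inertia group is normal. This idea goes back to the work of Abhyankar and Fulton on covers branched along nodal curves; see [Fu].

*Proof.* Embed the Galois extensions $\mathbb C(U)$ and $\mathbb C(M)$ of $\mathbb C(X)$ in one algebraic closure. Their intersection is the fixed field of a normal subgroup of $H$.

If this subgroup is proper, then $\mathbb C(Y)\subset\mathbb C(U)$. So $\mathbb C(Y)=\mathbb C(U)^{G_0}$ for a normal subgroup $G_0$. Both $Y$ and $U/G_0$ are the normalization of $X$ in this field, and we are done.

Otherwise the compositum has Galois group $G\times H$ over $\mathbb C(X)$. We derive a contradiction. Let $Z$ be the normalization of $M/H$ in the compositum. Then $Z$ is irreducible, $Z/G=M$, and $Z/H$ is an open subset of $U$. Let $C\subset Z$ be the preimage of $S$. It is a nonempty curve, and it is connected by the connectedness theorem.

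The group $H$ acts freely on $Z\setminus C$. By purity, $Z\to Z/H$ is étale. Hence **$Z$ is smooth and $H$ acts freely on $Z$.**

Let $z\in C$, with image $m\in M$ and stabilizer $\Gamma_z\subset G\times H$. Since $H$ fixes $m$ and $G$ is transitive on the fibre over $m$, there is an exact sequence
$$1\to G_z\to\Gamma_z\to H\to1.$$
The germ $(Z,z)/G_z$ is $H$-equivariantly isomorphic to $(M,m)$. Linearize $\Gamma_z$ and apply Lemma 2.1. We find that $I_z=[\Gamma_z,\Gamma_z]$ maps isomorphically onto $H$ and fixes $C$ pointwise near $z$.

For $z'\in C$ near $z$ we therefore have $I_z\subset\Gamma_{z'}$, and so
$$I_z=[I_z,I_z]\subset I_{z'}.$$
The two groups have the same order, so they are equal. As $C$ is connected, $I=I_z$ is independent of $z$. As $C$ is stable under $G\times H$, the subgroup $I$ is normal in $G\times H$.

The normal subgroups $I$ and $G\times1$ meet trivially, so they commute. Thus $I$ is the graph of a homomorphism from $H$ to the centre of $G$. Since $H$ is perfect, $I=1\times H$. Then $H$ fixes $C$ pointwise, which contradicts the freeness of its action. ∎

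## 3. Proof of Theorem A

We compactify $P^\circ/H$ without adding singular points, in such a way that the cover $Y$ of Theorem 2.2 acquires a non-quotient singularity.

**Step 1: a first compactification.** Let $P_1$ be the blow-up of $\mathbb P(V\oplus\mathbb C^2)$ along $\mathbb P(V)$. Its exceptional divisor is $\mathbb P(V)\times\mathbb P^1$, and $-1\in H$ acts as a reflection along this divisor. Hence $Y_1=P_1/\{\pm1\}$ is smooth away from $S$. We keep the name $S$ for the images of this line.

The group $A_5=H/\{\pm1\}$ acts on $Y_1$. Away from $S$, nontrivial stabilizers occur only along the disjoint curves $\{p\}\times\mathbb P^1$, where $p$ is one of the finitely many points of $\mathbb P(V)$ with nontrivial stabilizer in $A_5$. These stabilizers are cyclic, and their orders are 2, 3 and 5.

Choose homogeneous coordinates $(v_1:v_2:c_1:c_2)$ so that $p=(1:0)$ and its stabilizer in $H$ is generated by $\operatorname{diag}(\zeta,\zeta^{-1})$. A chart of $P_1$ has coordinates
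$$\xi=v_2/v_1,\qquad t=c_1/v_1,\qquad s=c_2/c_1 .$$
The corresponding chart of $Y_1$ has coordinates $(\xi,t^2,s)$, on which the generator acts with weights $(\zeta^{-2},\zeta^{-2},1)$. So the stabilizer acts by scalars on the normal bundle of $\{p\}\times\mathbb P^1$.

Let $Y_2$ be the blow-up of $Y_1$ along all these curves. Away from $S$, every nontrivial stabilizer on $Y_2$ is generated by a reflection. Hence
$$X_2=Y_2/A_5$$
is projective, contains $P^\circ/H$, and is smooth away from $S$.

Fix a point of $Y_2\setminus S$ with stabilizer of order 2, and let $q\in X_2$ be its image. In analytic coordinates at these points, the quotient map is
$$(x,y,u)\mapsto(x,y,z),\qquad z=u^2 .$$

**Step 2: blowing up a tangent curve.** Let $\eta\subset X_2$ be the subscheme of length 3 at $q$ with ideal $\mathcal I=(y,\ z-x^2,\ x^3)$. Take $k$ large enough that $\mathcal I(k)$ is globally generated, and let $\Lambda$ be the zero scheme of two general sections.

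By Bertini's theorem, $\Lambda$ is a curve that misses $S$ and is smooth away from $q$. At $q$, the differentials of the two sections span $\langle dy,dz\rangle$, so $\Lambda$ is smooth there too. Since $\eta\subset\Lambda$, the function $z|_\Lambda$ vanishes to order exactly 2 at $q$. After changing the coordinates $x$ and $y$, we may assume that near $q$
$$\Lambda=\{y=0,\ z=x^2\}.$$

Define
$$X=\operatorname{Bl}_\Lambda X_2 .$$
This threefold is projective, contains $P^\circ/H$, and is smooth away from $S$. The open set $P^\circ/H$ is covered by two copies of $(V/H)\times\mathbb A^1$. So $X$ has the stated singularities. It is rational, because the unirational surface $V/H$ is rational.

One chart of the blow-up has coordinates $(x,y,w)$, with $z=x^2+yw$. The variety $Y$ of Theorem 2.2, for $M=P^\circ$, is the normalization of $X\times_{X_2}Y_2$. This fibre product contains the normal germ
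$$u^2=x^2+yw .$$
So $Y$ has a three-dimensional ordinary double point. Its link $S^2\times S^3$ is simply connected. An isolated three-dimensional quotient singularity has link $S^5/K$, for a nontrivial group $K$ acting freely. Hence the double point is not a quotient singularity, and by Theorem 2.2, **$X$ is not a global quotient.**

**Step 3: higher dimensions.** Suppose that $(X\times\mathbb P^{n-3})\setminus B=U/G$, with $U$ smooth and $B$ closed of codimension at least 4. For general $t\in\mathbb P^{n-3}$, the fibre $X\times\{t\}$ misses $B$, and $U_t$ is smooth by generic smoothness. Taking $G$-invariants is exact, so $U_t/G=X$. This contradicts Step 2.

**Step 4: ample canonical class.** The threefold $X$ is Gorenstein. Choose a very ample divisor $L$ with $K_X+L$ ample. Let $X'\to X$ be the double cover branched along a general $D\in|2L|$. Then $K_{X'}$ is ample, and $X'$ is smooth over $X\setminus S$.

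Put $M=X'\times_XP^\circ$, so that $M/H$ is open in $X'$. Near the preimage of $S$, the variety $M$ has an equation $u^2=g(v,s)$. Here $v\in V$, the function $g$ is $H$-invariant, and $g(0,s)$ has simple zeros. At each point over $S$, either $(v,s)$ or $(v,u)$ is a system of local coordinates. Thus $M$ satisfies the hypotheses of Theorem 2.2, and $X'$ has the stated singularities along a smooth curve.

The cover of $X'$ in Theorem 2.2 is the normalization of $X'\times_XY$. Since $D$ misses the image of our double point of $Y$, this cover also has an ordinary double point. So $X'$ is not a global quotient. ∎

## 4. Proof of Theorem B

We construct a toric threefold on which every non-toric prime divisor is too singular to be part of a branch divisor. This is a quantitative form of the absence of nontrivial nef line bundles on certain complete toric threefolds, studied by Fujino and Payne [FP].

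**Lemma 4.1.** *Let $\pi:U\to X=U/G$ be a global quotient, with reduced branch divisor $D$. Let $Z\subset X$ be a subvariety of codimension 2 that is not contained in $\operatorname{Sing}X$. Then $\operatorname{mult}_ZD\le3$.*

*Proof.* We may assume that $X$ is smooth. We have $K_U=\pi^*(K_X+\Delta)$, where $\Delta=\sum(1-1/r_i)D_i$ and $r_i\ge2$ is the ramification index over the component $D_i$ of $D$. Since $U$ is smooth, the pair $(X,\Delta)$ is Kawamata log terminal [KM, Proposition 5.20]. Blowing up the generic point of $Z$ gives the discrepancy $1-\operatorname{mult}_Z\Delta$, which must exceed $-1$. As $\Delta\ge D/2$, we get $\operatorname{mult}_ZD<4$. ∎

**The fan.** In $N=\mathbb Z^3$, put
$$v=(6,1,0),\qquad w=(-6,0,-1),$$
$$\sigma_1=\langle v,w\rangle=\{y\ge0\ge z,\ x=6(y+z)\}.$$
This is a smooth two-dimensional cone. Let $\sigma_2$ and $\sigma_3$ be its images under cyclic permutation of the coordinates, with $\sigma_2=\{z\ge0\ge x,\ y=6(z+x)\}$. Let
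$$\tau=\langle(1,1,0),(0,1,1),(1,0,1)\rangle .$$
The cone $\tau$ defines $\mathbb C^3/\{\pm1\}$, and its proper faces are smooth.

A point of $\sigma_1\cap\sigma_2$ has $z=0$, $x=6y$ and $y=6x$. A point of $\sigma_1\cap\tau$ has $z=0$, $x=6y$ and $x=y$. By symmetry, any two of the four cones meet only at $0$. Together with their faces, they form a fan.

By Sumihiro's equivariant completion theorem [Su], this fan is a subfan of a complete fan. Apply the usual toric resolution procedure [CLS, §11.1] to all cones other than $\tau$. It first makes the fan simplicial, without changing any simplicial cone. It then subdivides at points in the relative interiors of singular cones other than $\tau$. None of these cones is a face of $\tau$ or of a $\sigma_i$, so our four cones survive. Now $\tau$ is the only singular cone.

Finally, choose a smooth maximal cone, with primitive generators $a,b,c$. Subdivide it at $d=a+b+c$. Then subdivide $\langle a,b,d\rangle$ at $e=a+b+d$, and $\langle b,c,d\rangle$ at $e'=b+c+d$. Call the resulting fan $\Sigma$. Its toric variety $X$ is complete and has exactly one singular point, of the required type.

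Suppose that $X=U/G$ with $U$ smooth.

**The branch divisor is toric.** Let $D$ be a prime divisor on $X$ that meets the torus. On the torus it is defined by a Laurent polynomial whose set $A$ of exponents has at least two elements. Put $h(n)=\min_{\mu\in A}\langle\mu,n\rangle$.

The chart of $\sigma_1$ is $\mathbb C^2\times\mathbb C^*$. An equation of $D$ on this chart is obtained by dividing the Laurent polynomial by $x_1^{h(v)}x_2^{h(w)}$. So the multiplicity of $D$ along $\{0\}\times\mathbb C^*$ is
$$h(v+w)-h(v)-h(w).$$

Let $\ell\ge1$ be the largest of the widths of $A$ in the three coordinate directions. By the symmetry among the $\sigma_i$, we may assume that it is attained in the first coordinate. Multiplying by a monomial, we may assume that $A\subset[0,\ell]^3$. Then $A$ contains a point with $\mu_1=0$ and a point with $\mu_1=\ell$. Since $v+w=(0,1,-1)$, we obtain
$$h(v+w)\ge-\ell,\qquad h(v)\le\ell,\qquad h(w)\le-6\ell .$$
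The multiplicity is therefore at least $4\ell\ge4$. By Lemma 4.1, $D$ is not a component of the branch divisor.

**No toric cover is smooth.** By purity, $U\to X$ is étale over the torus. A connected finite étale cover of a torus is an isogeny. So $U$ is the toric variety of $\Sigma$ with respect to a sublattice $N'\subset N$ of finite index.

For each primitive ray generator $r\in N$, let $m_r$ be the least positive integer with $m_rr\in N'$. Let $\langle r,s,t\rangle$ be a maximal cone other than $\tau$. Then $r,s,t$ is a basis of $N$. Since $U$ is smooth, $m_rr,m_ss,m_tt$ is a basis of $N'$. Hence
$$m_rm_sm_t=[N:N'] .$$

The three maximal cones containing $e$ now give $m_a=m_b=m_d$. The three containing $e'$ give $m_b=m_c=m_d$. Call the common value $m$. The cone $\langle a,c,d\rangle$ then shows that $N'=mN$. But $\tau$ is singular with respect to $mN$, which contradicts the smoothness of $U$. ∎

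## 5. Proof of Theorem C

We prove a more precise statement.

**Theorem 5.1.** *Let $X$ be a quasi-projective variety with quotient singularities, and let $F\subset X$ be a finite set. There is a closed subset $B\subset X$, disjoint from $F$, such that $B\cap X_{\rm sm}$ has codimension at least 4 in $X_{\rm sm}$ and $X\setminus B$ is a global quotient.*

Following [KV], we use complete intersections in a projective bundle. We then pass to the Galois closure, as is done for generic projections of surfaces in [MT]. The main point is to control the singularities of this closure.

### 5.1. A universal Galois cover

We may assume $n=\dim X\ge2$. Fix $m\ge7$, and put
$$W=H^0(\mathbb P^n,\mathcal O(m))^{\oplus n},\qquad d=m^n .$$
The group $GL_n\times\mathbb C^*$ acts on $W$, the first factor through $\mathbb P^n=\mathbb P(\mathbb C^n\oplus\mathbb C)$ and the second by scalars.

For $w\in W$, let $Z_w\subset\mathbb P^n$ be its zero scheme. Let $W_0\subset W$ be the dense open set where $Z_w$ consists of $d$ distinct points. The orderings of these points form an $S_d$-torsor $\widetilde W_0\to W_0$.

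Let $\widetilde W$ be the normalization of $W$ in $\widetilde W_0$. The action of $GL_n\times\mathbb C^*$ lifts to $\widetilde W$ and commutes with $S_d$. Let $\Xi\subset W$ be the image of $\operatorname{Sing}\widetilde W$. It is closed and invariant.

**Lemma 5.2.** *The set $\Xi$ has codimension at least 4.*

*Proof.* Call $w$ *good* if $Z_w$ is a finite disjoint union of schemes $\operatorname{Spec}\mathbb C[t]/(t^{l_i})$ with $\sum(l_i-1)\le3$. If $w$ is not good, then $Z_w$ contains a subscheme of one of two types:

- (a) $\operatorname{Spec}\mathbb C[s,t]/(s,t)^2$;
- (b) a disjoint union of $r\le4$ schemes $\operatorname{Spec}\mathbb C[t]/(t^{k_i+1})$, with $k_i\ge1$ and $\sum k_i=4$.

Indeed, if (a) does not occur, all tangent spaces of $Z_w$ have dimension at most one. Each completed local ring is then $\mathbb C[[t]]$ or $\mathbb C[t]/(t^l)$, and so (b) occurs.

Subschemes of type (a) have length 3 and form a family of dimension $n+2(n-2)$. Those of type (b) have length $r+4$ and form families of dimension $rn+4(n-1)$. In each case the length $\lambda$ is at most 8, and the family has dimension $n\lambda-4$. Since $m\ge\lambda-1$, containing a given such subscheme imposes $n\lambda$ independent linear conditions on $w$. So the elements that are not good lie in a closed set of codimension at least 4.

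It remains to show that $\widetilde W$ is smooth over a good point $w_0=(f_1,\dots,f_n)$. Let $\xi=\bigsqcup\xi_i$ be the union of the nonreduced components of $Z_{w_0}$. Its length is at most 6. Near $\xi_i$, choose coordinates $(t,y_1,\dots,y_{n-1})$ in which its ideal is $(t^{l_i},y_1,\dots,y_{n-1})$.

Near $w_0$, the complete intersections $Z_w$ form a finite flat family. The algebra of the part of $Z_w$ near $\xi_i$ has basis $1,t,\dots,t^{l_i-1}$. So this part is defined by equations
$$P_i(t,w)=0,\qquad y_j=Q_{ij}(t,w),$$
where $P_i$ is monic of degree $l_i$ in $t$, and all coefficients are holomorphic in $w$. Let $c(w)\in\prod\mathbb C^{l_i}$ be the tuple of non-leading coefficients of the $P_i$.

We claim that $c$ is a submersion at $w_0$. Trivialize $\mathcal O(m)$ near $\xi$, and let $J$ be the ideal of $\xi$. The $f_j$ form a basis of the $\mathcal O_\xi$-module $J/J^2$. The first-order deformation of $\xi$ in a direction $g=(g_j)\in W$ is the homomorphism
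$$J/J^2\to\mathcal O_\xi,\qquad f_j\mapsto g_j|_\xi .$$
Every homomorphism arises in this way, because $W\to H^0(\mathcal O_\xi)^{\oplus n}$ is onto. On $\xi_i$, this homomorphism sends $t^{l_i}$ to the derivative of $P_i$ in the direction $g$. Since $t^{l_i},y_1,\dots,y_{n-1}$ is also a basis of $J/J^2$ there, these derivatives can be prescribed arbitrarily. This proves the claim.

Pull back along $c$ the map $\prod\mathbb C^{l_i}\to\prod\mathbb C^{l_i}$ that sends ordered roots to coefficients. By the claim, the result is a manifold $\mathcal R$, finite and flat over a neighbourhood of $w_0$. Over $W_0$, it parametrizes orderings of the points of $Z_w$ near each $\xi_i$. The remaining points of $Z_w$ are single-valued functions of $w$.

Thus, near $w_0$, the cover $\widetilde W_0$ is a disjoint union of copies of $\mathcal R|_{W_0}$. By uniqueness of normalization, $\widetilde W$ is there a disjoint union of copies of $\mathcal R$. ∎

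**Lemma 5.3.** *Let $K\subset GL_n$ be finite, and let $m$ be sufficiently divisible. Then a general $w\in W^K$ lies in $W_0$, and $K$ acts freely on the fibre of $\widetilde W_0$ over $w$.*

*Proof.* For such $m$, the invariant forms of degree $m$ have no common zero on $\mathbb P^n$. The action of $K$ on $\mathbb P(\mathbb C^n\oplus\mathbb C)$ is faithful, so its non-free locus has dimension less than $n$. By Bertini's theorem, $n$ general invariant forms meet transversally and outside that locus. So $K$ acts freely on $Z_w$, and hence on its set of orderings. ∎

### 5.2. Proof of Theorem 5.1

At each $x\in F$, choose an analytic chart $\Omega_x/K_x$ centred at $x$. Here $\Omega_x\subset\mathbb C^n$ is a ball about $0$, and $K_x$ is a finite unitary group without reflections. Choose $m\ge7$ so that Lemma 5.3 holds for all the $K_x$.

On $X_{\rm sm}$, consider the tensor bundle
$$\mathcal E=\operatorname{Sym}^m(\Omega^1\oplus\mathcal O)^{\oplus n},$$
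whose fibre is $W$. Let $\mathcal F$ be its coherent reflexive extension to $X$.

The map $\Omega_x\to\Omega_x/K_x$ is étale outside codimension 2. So tensor fields on the smooth locus of the chart pull back to invariant tensor fields on all of $\Omega_x$; compare [LMP, Corollary 3.5.1]. Thus the analytic sections of $\mathcal F$ on the chart are exactly the $K_x$-equivariant holomorphic maps $\Omega_x\to W$.

Choose a line bundle $\mathcal L$ on $X$ and a finite-dimensional space $\Theta$ of sections generating $\mathcal F\otimes\mathcal L$. After trivializing $\mathcal L$ near $x\in F$, evaluation at the centre of the chart is a surjection
$$\Theta\to W^{K_x}.$$

The bundle $\mathcal E\otimes\mathcal L$ has structure group $GL_n\times\mathbb C^*$. Form the associated bundles $\widetilde{\mathcal W}$ and $\Xi_X$ over $X_{\rm sm}$, with fibres $\widetilde W$ and $\Xi$. The evaluation map
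$$X_{\rm sm}\times\Theta\to\operatorname{Tot}(\mathcal E\otimes\mathcal L)$$
is smooth and surjective. By Lemma 5.2, the preimage of $\Xi_X$ has codimension at least 4. Away from this preimage, the pullback of $\widetilde{\mathcal W}$ is smooth.

By generic smoothness and Lemma 5.3, a general $\theta\in\Theta$ has the following properties.

1. The set $B_0=\theta^{-1}(\Xi_X)$ has codimension at least 4 in $X_{\rm sm}$.
2. The finite flat cover $U_0=\theta^*\widetilde{\mathcal W}$ of $X_{\rm sm}\setminus B_0$ is smooth over ℂ and is generically an $S_d$-torsor.
3. For each $x\in F$, the value of $\theta$ in $W^{K_x}$ satisfies the conclusion of Lemma 5.3.

Let $U$ be the normalization of $X$ in $U_0$. It may be disconnected. We have $U/S_d=X$, and $U$ is smooth at all points over $X_{\rm sm}\setminus B_0$.

Let $x\in F$. Shrink $\Omega_x$ so that the equivariant map $\theta:\Omega_x\to W$ takes values in $W_0$. Then $\widetilde\Omega=\theta^*\widetilde W_0$ is a disjoint union of copies of $\Omega_x$, and by (3) the group $K_x$ permutes these copies freely. So $\widetilde\Omega/K_x$ is a manifold. It is finite over the chart and agrees with $U_0$ over a dense open subset. By uniqueness of normalization, it is the part of $U$ over the chart. Hence $U$ is smooth at all points over $F$.

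Let $B$ be the image of $\operatorname{Sing}U$ in $X$. Then $B\cap F=\varnothing$ and $B\cap X_{\rm sm}\subset B_0$, and $X\setminus B$ is a global quotient. ∎

### 5.3. Deduction of Theorem C

For (3), let $F$ contain a point of each irreducible component of $\operatorname{Sing}X$. The singular locus has codimension at least 2, and $B$ contains none of its components. So $B$ has codimension at least 3.

For (2), take $F=\operatorname{Sing}X$. Then $B\subset X_{\rm sm}$ has codimension at least 4, so it is empty.

For (1), normal curves are smooth, so let $X$ be a surface. Embed $X$ in a complete normal surface, and resolve the singular points outside $X$. The resulting complete surface has only rational singularities, so it is projective [Ar, Theorem 2.3]. Hence $X$ is quasi-projective, and (3) applies with $B=\varnothing$. ∎

**Cases not decided here.** These results leave open the restriction of Fulton's question to affine varieties of dimension at least 3, and to projective varieties of dimension at least 4 with isolated singularities. We make no claim in positive characteristic.
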